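\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Pp}[subsubsection]{Proposition}
\newtheorem{Lm}[subsubsection]{Lemma}
\newtheorem{Def}[subsubsection]{Definition}
\newtheorem{Rem}[subsubsection]{Remark}

\newcommand{\on}{\operatorname}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\sT}{\mathsf T}
\newcommand{\rH}{\mathrm H}
\newcommand{\pH}{{}^p\mathrm H}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Shv}{\on{Shv}}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
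\newcommand{\Ext}{\on{Ext}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\Nilp}{\on{Nilp}}
\newcommand{\SiSu}{\on{SS}}
\newcommand{\Gys}{\on{Gys}}
\newcommand{\id}{\on{id}}

\begin{document}

\title{On the automorphic sheaves for metaplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex projective curve of genus at least two, and let $H$ be the dual group of a metaplectic extension, of any degree, of an almost simple group. We attach a nonzero perverse Hecke eigen-sheaf to every irreducible $H$-local system on $X$ which lifts to the simply connected cover of $H$. The proof deforms an Eisenstein series by means of the Chern class of the determinant line bundle. This gives a sheaf with a partial Hecke property, which we then extend to the full one.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{} Let $X$ be a smooth connected projective curve over $\CC$ of genus $g\ge 2$, and let $G$ be an almost simple group. A metaplectic extension of $G$ gives a gerbe over the stack $\Bun_G$ of $G$-torsors on $X$. The representations of the metaplectic dual group $H$ act by Hecke functors on the sheaves twisted by this gerbe \cite{FL, R, GL}. The basic existence problem of this theory is whether each irreducible $H$-local system is the eigenvalue of a nonzero Hecke eigen-sheaf.

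Call an $H$-local system \emph{topologically trivial} if it lifts to the simply connected cover of $H$. For all $G$ and all degrees of the extension we prove two statements (Theorem~\ref{Thm_main}):
\begin{itemize}
\item[i)] Every irreducible topologically trivial $H$-local system is the eigenvalue of a nonzero constructible perverse Hecke eigen-sheaf.
\item[ii)] Every semisimple topologically trivial $H$-local system is the Langlands parameter of a simple twisted perverse sheaf with nilpotent singular support.
\end{itemize}
For simply connected $H$ this settles the problem completely. Examples are all the extensions of $G_2$, $F_4$ and $E_8$, those of $\on{Sp}_{2m}$ of even degree, and those of $\on{SL}_m$ of degree divisible by $m$. For other $H$ we do not reach the topologically nontrivial local systems, cf. Remark~\ref{Rem_final}. We make no claim about uniqueness, or about curves in positive characteristic.

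\subsubsection{} For the trivial gerbe the existence of eigen-sheaves is part of the geometric Langlands conjecture, now a theorem (\cite{GLC4, GLC5}; see \cite{GR, O} for positive characteristic). For general $G$ it rests on the construction of Beilinson and Drinfeld \cite{BD}, which uses the centre of the affine algebra at the critical level. This centre is absent at the fractional levels of the metaplectic theory.

In the metaplectic case Lysenko constructed eigen-sheaves for tori \cite{L2}, the Eisenstein series \cite{L3}, the theta-sheaf for the double cover of $\on{Sp}_{2m}$ \cite{L4}, and theta-lifts to the double cover of $\on{SL}_2$ \cite{L5}. More recently Bogdanova proved a non-vanishing theorem for Whittaker coefficients of cuspidal twisted $\mathcal D$-modules \cite{Bo}, and Park established the spectral action on twisted Betti sheaves \cite{P}. These two results start from a given sheaf. To our knowledge, eigen-sheaves for general irreducible local systems were available only for the double cover of $\on{SL}_2$ and in the cases that reduce to the trivial gerbe.

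\subsubsection{} Our starting point is the strategy used by Lysenko for $\on{GSp}_4$ in \cite{L1}. There a lifting functor, applied backward, produces a sheaf having only a part of the Hecke property. That part already forces the singular support to be nilpotent. The rest is recovered by letting the functions on a scheme of liftings act, and passing to a closed point (\cite{L1}, Section~3.1 and Appendix~B). We follow this plan with an even weaker partial property: the sheaf is only asked to have a Langlands parameter. Proposition~\ref{Pp_extend} extends it to the full Hecke property.

To find a sheaf with a prescribed parameter we begin with an Eisenstein series, whose parameter is read off from its constant term. We then show that a perverse eigen-sheaf follows any first order deformation of its eigenvalue. Iterating, we move it along arbitrarily long jets of a curve in the variety of local systems. Finally we take the product of all these deformations in the category of ind-constructible sheaves with coefficients in the coordinate ring of the curve. The product has a constructible torsion-free subquotient, which can be specialized at every point of the curve. Neither opers nor the geometric Langlands equivalence are used.

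\subsubsection{} Several ingredients have precedents in the untwisted theory. Lemma~\ref{Lm_xi} is a small piece of the derived Satake equivalence \cite{BF}. That the derived Satake category moves sheaves along the stack of local systems is an idea found in Beraldo's work \cite{Be}, and a flat connection on that stack plays a central role in \cite{GLC4}. Commutators supported on the diagonal of $X^2$ and Atiyah classes are used for periods in \cite{LW, CW}. Exactness of Hecke functors on tempered objects is due to F\ae rgeman and Raskin \cite{FR}, by another method. Our infinite product replaces Beilinson's spectral projector from \cite{AGKRRV}, and Appendix~\ref{App} adapts an argument of that paper.

\subsubsection{Organization} Section~\ref{Sect_Hecke} contains the definitions and the known results that we need. In Section~\ref{Sect_results} we state five propositions and derive the main theorem from them. They are proved in Section~\ref{Sect_proofs}. Appendix~\ref{App} deals with singular supports.

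\subsection{Notation}

\subsubsection{} All schemes and stacks are over $\CC$, and sheaves are taken in the classical topology. Let $A$ be a field or a Dedekind domain containing $\CC$. For a scheme $S$ of finite type, $\Shv(S,A)$ is the ind-completion of the DG-category of bounded algebraically constructible complexes of $A$-modules. For a stack we take the limit over smooth charts. Unless stated otherwise, $A=\CC$.

We use the perverse t-structure, with cohomology functors $\pH^i$. A \emph{perverse sheaf} is any object of its heart. It is \emph{constructible} if it is so on each chart of finite type. Every perverse sheaf is the union of its constructible subobjects, and subquotients of constructible perverse sheaves are constructible. The singular support $\SiSu(F)$ is the union of the singular supports of the constructible subquotients of all $\pH^i(F)$.

\subsubsection{} Fix a maximal torus and a Borel subgroup $T\subset B\subset G$. Let $\Lambda$ be the lattice of coweights, $r$ its rank, and $\kappa(\lambda,\mu)=\sum_\alpha\alpha(\lambda)\alpha(\mu)$ the Killing form. Let $\cL$ be the line bundle on $\Bun_G$ with fibre $\det\on{R\Gamma}(X,\fg_\cP)$ at $\cP$.

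Fix $N\ge1$ and a faithful character $\zeta$ of $\mu_N$. A \emph{twisted} sheaf is a sheaf on the gerbe of $N$-th roots of $\cL$ on which $\mu_N$ acts by $\zeta$. All sheaves on $\Bun_G$ below are twisted. For $G$ simply connected with dual Coxeter number $\check h$, the extension of degree $n$ corresponds to $N=2\check hn$.

The dual group $H$ is almost simple of rank $r$. Its weight lattice is $\{\lambda\in\Lambda\mid\kappa(\lambda,\Lambda)\subset N\ZZ\}$, which contains $N\Lambda$. Write $\fh$ for its Lie algebra and $V^\lambda$ for the irreducible representation with extremal weight $\lambda$.

\subsubsection{}\label{Sect_Z} Fix $x\in X$ and put $X^\circ=X-x$, $\Gamma=\pi_1(X,x)$ and
$$
Z=\Hom(\Gamma,H)=\Spec R.
$$
By a theorem of J.~Li \cite{Li}, the connected components of $Z$ are irreducible, and they are indexed by the obstruction to lifting to the simply connected cover. So the topologically trivial local systems form one irreducible component $Z^0$.

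For a $\CC$-algebra $A$, a point $\sigma\in Z(A)$ and $V\in\Rep(H)$, we have the local system $V_\sigma$ of $A$-modules on $X$. For $\sigma\in Z(\CC)$ let $S_\sigma\subset H$ be its centralizer. We call $\sigma$ \emph{semisimple} if the Zariski closure of its image is reductive, and \emph{irreducible} if the image lies in no proper parabolic subgroup. Semisimple points are those with closed orbits, and these orbits correspond to the maximal ideals $\fm_\sigma\subset R^H$. If $\sigma$ is irreducible, then $S_\sigma$ is finite and the orbit of $\sigma$ is the only one over $\fm_\sigma$.

\section{Metaplectic Hecke functors and the spectral action}
\label{Sect_Hecke}

\subsection{Hecke functors}

\subsubsection{} For a finite set $I$ let $\cH_I\to X^I$ be the local Hecke stack. It classifies points $x_i\in X$, two $G$-torsors $\cP,\cP'$ on their formal neighbourhood, and an isomorphism between the torsors away from the $x_i$. It carries the relative determinant line bundle $\cL_I$ of $\fg_\cP$ and $\fg_{\cP'}$, which is multiplicative under composition of modifications.

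The twisted Satake equivalence \cite{FL, R, GL} attaches functorially to $V\in\Rep(H^I)$ a complex $\cS_V$ on $\cH_I$, twisted with respect to $\cL_I$, with the following properties.
\begin{itemize}
\item $\cS_V$ is universally locally acyclic over $X^I$ and perverse on the fibres.
\item Over a point of $X$, the functor $V\mapsto\cS_V$ identifies $\Rep(H)$ with the category of twisted perverse sheaves of finite length. The sheaf $\cS_{V^\lambda}$ is the intermediate extension of a twisted local system of rank one on the stratum containing the pairs of $T$-torsors $(\cP,\cP(\lambda x_1))$.
\item $\cS_{V\boxtimes W}$ is identified with both convolutions $\cS_V\star\cS_W$ and $\cS_W\star\cS_V$, and its restriction to the diagonal is $\cS_{V\otimes W}$. These identifications are associative and symmetric.
\end{itemize}
As usual, the commutativity isomorphisms are corrected by a sign depending on the central characters, and we use the corrected ones throughout. We have also fixed a square root of the canonical bundle of $X$. It trivializes the gerbe for the centre of $H$ that appears in \cite{GL}.

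\subsubsection{} On the global Hecke stack let $\pi$ be the projection to $(\cP,(x_i))\in\Bun_G\times X^I$, and $h$ the projection to $\cP'\in\Bun_G$. Put
$$
\sT_V(F)=\pi_*(\cS_V\otimes h^*F).
$$
This also makes sense with parameters. We order the convolution so that $\cS_V\star\cS_W$ gives $\sT_V\sT_W$. For $V\in\Rep(H)$ let $\sT_{V,x}$ be the restriction of $\sT_V$ to $x$.

\begin{Def}\label{Def_eigen}
Let $\sigma\in Z(A)$. A $\sigma$-Hecke eigen-sheaf is an object $F$ on $\Bun_G$ with coefficients in $A$, together with isomorphisms
$$
\sT_V(F)\simeq F\boxtimes_AV_\sigma
$$
functorial in $V\in\Rep(H)$ and equal to the identity for $V=\CC$. Their iterates over $X^2$ must be compatible with the permutation of the factors and with the restriction to the diagonal.
\end{Def}

This is the definition used in \cite{L1}, up to a shift. We also allow $A$ to be a finite-dimensional commutative algebra; then $F$ is an $A$-module in sheaves over $\CC$. For perverse $F$ the higher coherences are automatic, since there are no negative $\Ext$'s.

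\subsection{Nilpotent sheaves}

Let $\Nilp\subset T^*\Bun_G$ be the cone of nilpotent Higgs fields. Call $F$ \emph{nilpotent} if $\SiSu(F)\subset\Nilp$. The cone is Lagrangian \cite{Gi}. So each chart of finite type has one stratification along which all nilpotent perverse sheaves are locally constant.

\begin{Thm}[Nadler--Yun \cite{NY}; Park \cite{P} in the twisted case]\label{Thm_NY}
Consider twisted complexes of sheaves of $\CC$-vector spaces on $\Bun_G$ with singular support in $\Nilp$, with no finiteness condition on the stalks.

\noindent i) For such $F$ and $V\in\Rep(H^I)$, the singular support of $\sT_V(F)$ lies in the product of $\Nilp$ with the zero section. In particular, $\sT_V(F)$ is locally constant along $X^I$.

\noindent ii) The action $V\mapsto\sT_{V,x}$ on these complexes extends to the tensor category of $H$-equivariant $R$-modules of the form $V\otimes R$. The tautological action of $\Gamma$ on $V\otimes R$ gives the monodromy of $\sT_V(F)$ along $X$.
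\end{Thm}

We apply this to an ind-constructible object by taking its colimit among all sheaves. This operation commutes with the Hecke functors. On nilpotent objects it is t-exact, and it is fully faithful on nilpotent perverse sheaves. The following converse to i) is proved in Appendix~\ref{App}. For $N=1$ it is (\cite{AGKRRV}, Theorem~14.4.4).

\begin{Pp}\label{Pp_nilp}
Let $F$ be an ind-constructible object on $\Bun_G$ with coefficients in a field. Assume that for all $V\in\Rep(H)$ the covectors in $\SiSu(\sT_VF)$ have zero component along $X$. Then $F$ is nilpotent. In particular, Hecke eigen-sheaves over a field are nilpotent.
\end{Pp}

\subsection{Parameters and framings}

\subsubsection{} By Theorem~\ref{Thm_NY}, $R^H$ acts on each nilpotent object. The action commutes with all morphisms and with the functors $\sT_{V,x}$. Its operators are the excursion operators: each is a linear combination of composites of a monodromy along $X^I$ with two maps induced by morphisms in $\Rep(H)$. Hence $f\in R^H$ acts on a nilpotent $\sigma$-Hecke eigen-sheaf by $f(\sigma)$. We retain this as our partial Hecke property.

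\begin{Def}
Let $\sigma\in Z(\CC)$ be semisimple. A nilpotent object $F$ \emph{has parameter} $\sigma$ if $\fm_\sigma$ acts on it by zero. We call $\sigma$ \emph{regular} if $S_\sigma$ acts trivially on its Lie algebra $\fs_\sigma=\rH^0(X,\fh_\sigma)$.
\end{Def}

Irreducible local systems are regular. So are those whose image is Zariski dense in a maximal torus.

\begin{Lm}\label{Lm_param}
Let $F$ have parameter $\sigma$.

\noindent i) $\CC[\Gamma]$ acts on $\sT_{V,x}F$ through a finite-dimensional algebra whose simple modules are the constituents of $V_\sigma$.

\noindent ii) If $\sigma$ is regular, some $u\in\CC[\Gamma]$ of augmentation $1$ acts on $\sT_{\fh,x}F$ as an idempotent with image isomorphic to $\fs_\sigma\otimes F$.
\end{Lm}

\begin{proof}
The finite-dimensional algebra $\cE_V=(\End V\otimes R/\fm_\sigma R)^H$ acts on $\sT_{V,x}F$. Evaluation at $\sigma$ maps it onto $\End_{S_\sigma}(V)$, because the orbit of $\sigma$ is closed. The kernel is nilpotent by Cayley--Hamilton, since the coefficients of a characteristic polynomial lie in $R^H/\fm_\sigma=\CC$. This gives i).

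For ii), the image of $\CC[\Gamma]$ in $\End(\fh_\sigma\oplus\CC)$ contains the projector onto the invariants $\fs_\sigma\oplus\CC$. Choose a preimage $u$ that is idempotent in $\cE_{\fh\oplus\CC}$. Let $V$ be the sum of $\fh$ and the trivial representation of $H$ on $\fs_\sigma$. In $\cE_V$ we have two idempotents: $u$ acting on the first summand, and the projector onto the second. By regularity they are equivalent modulo a nilpotent ideal, so they are equivalent.
\end{proof}

\subsubsection{}\label{Sect_framing} A \emph{framing} of $F$ is a module structure over the regular representation $\cO_H$, for the action of $\Rep(H)$ at $x$. For perverse $F$ it amounts to a tensor-compatible system of isomorphisms $\sT_{V,x}F\simeq F\otimes V$, cf. (\cite{L1}, Appendix~B). The free framed object on $F$ is $\sT_{\cO_H,x}F$.

Let $F$ be perverse, nilpotent and framed. By Theorem~\ref{Thm_NY}, the multiplication in $R$ gives a map $R\otimes F\simeq\sT_{R,x}F\to F$. It is an action of $R$ by framed endomorphisms, and it commutes with all framed morphisms. The monodromy of $\sT_VF$ is the tautological homomorphism $\Gamma\to H(R)$ acting on $F\otimes V$. A perverse sheaf that is locally constant along $X^I$ is determined, together with its morphisms, by one fibre and its monodromy.

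Consequently, for a finite-dimensional algebra $D$ and $\sigma\in Z(D)$, \emph{a nilpotent perverse $\sigma$-Hecke eigen-sheaf is the same as a framed nilpotent perverse sheaf of $D$-modules on which $R$ acts through $\sigma:R\to D$}.

\section{Main results}
\label{Sect_results}

The propositions of this section are proved in Section~\ref{Sect_proofs}.

\subsection{From parameters to eigen-sheaves}

\begin{Pp}\label{Pp_extend}
Let $F$ be a simple nilpotent perverse sheaf with regular parameter $\sigma$.

\noindent i) $\sT_{V,x}F$ is perverse for all $V\in\Rep(H)$.

\noindent ii) There are $\sigma'\in Z(\CC)$ lying over $\fm_\sigma$ and a nonzero nilpotent perverse $\sigma'$-Hecke eigen-sheaf.

\noindent iii) If $\sigma$ is irreducible, one may take $\sigma'=\sigma$, and the eigen-sheaf may be taken constructible.
\end{Pp}

\begin{Pp}\label{Pp_seed}
There is a simple nilpotent perverse sheaf whose parameter has Zariski dense image in a maximal torus of $H$.
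\end{Pp}

\subsection{Moving the eigenvalue}

\subsubsection{} For $V\in\Rep(H)$ let $c_V:\cS_V\to\cS_V[2]$ be the multiplication by the first Chern class of the relative determinant. Then $c_V\star\id_W$ and $\id_W\star c_V$ are two elements of $\Ext^2(\cS_{V\boxtimes W},\cS_{V\boxtimes W})$. For $v\in\End_H(V\otimes W)$ define a third one by
$$
\Gys(v):\ \cS_{V\boxtimes W}\longrightarrow\cS_{V\boxtimes W}\otimes\CC_\Delta\xrightarrow{\ v\ }\cS_{V\boxtimes W}\otimes\CC_\Delta\longrightarrow\cS_{V\boxtimes W}[2].
$$
Here $\Delta\subset X^2$ is the diagonal, and the last arrow comes from its cycle class.

\begin{Pp}\label{Pp_comm}
There is a nondegenerate tensor $\Omega\in(\fh\otimes\fh)^H$ such that for all $V,W\in\Rep(H)$
$$
\id_W\star\, c_V-c_V\star\id_W=\Gys(\Omega|_{V\otimes W}).
$$
\end{Pp}

\begin{Pp}\label{Pp_deform}
Let $D$ be a finite-dimensional commutative algebra, $D'=D[\epsilon]/\epsilon^2$, and let $\sigma'\in Z(D')$ reduce to $\sigma\in Z(D)$. Let $F$ be a nilpotent perverse $\sigma$-Hecke eigen-sheaf. Then there are a nilpotent perverse $\sigma'$-Hecke eigen-sheaf $F'$ and a $D$-linear exact sequence
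$$
0\to F\to F'\to F\to0
$$
such that $\epsilon$ acts on $F'$ as the composite $F'\to F\to F'$.
\end{Pp}

Note that $\sigma$ need not be a smooth point of $Z$.

\begin{Pp}\label{Pp_spread}
Assume that $\sigma_0\in Z(\CC)$ admits a nonzero nilpotent perverse Hecke eigen-sheaf. Then every semisimple $\sigma$ in the same component of $Z$ is the parameter of a simple nilpotent perverse sheaf.
\end{Pp}

\subsection{Automorphic sheaves for metaplectic groups}

\begin{Thm}\label{Thm_main}
Let $G$ be almost simple, $N\ge1$, and let $\sigma$ be a topologically trivial $H$-local system on $X$.

\noindent i) If $\sigma$ is irreducible, there is a nonzero constructible twisted perverse sheaf on $\Bun_G$, with nilpotent singular support, which is a $\sigma$-Hecke eigen-sheaf.

\noindent ii) If $\sigma$ is semisimple, it is the parameter of a simple nilpotent twisted perverse sheaf on $\Bun_G$.
\end{Thm}

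\begin{proof}
Apply Proposition~\ref{Pp_extend} ii) to the sheaf of Proposition~\ref{Pp_seed}. We get a nonzero nilpotent perverse eigen-sheaf for some $\sigma_0$. The closure of the orbit of $\sigma_0$ contains a homomorphism from $\Gamma$ to a torus. Such homomorphisms form a connected variety containing the trivial one, so $\sigma_0\in Z^0$. Now Proposition~\ref{Pp_spread} gives ii). Part i) follows from ii) and Proposition~\ref{Pp_extend} iii).
\end{proof}

\begin{Rem}\label{Rem_final}
i) The Riemann--Hilbert correspondence turns the sheaves of Theorem~\ref{Thm_main} i) into regular holonomic Hecke eigen-modules over the differential operators twisted by the corresponding rational power of $\cL$.

\noindent ii) Topological triviality is used only to find a starting point. For any other component of $Z$, Propositions~\ref{Pp_extend} and \ref{Pp_spread} give a dichotomy: either all its irreducible points have nonzero perverse eigen-sheaves, or none does. We expect the first alternative, but do not prove it.
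\end{Rem}

\section{Proofs}
\label{Sect_proofs}

\subsection{Proof of Proposition~\ref{Pp_comm}}

Write $\cS=\cS_{V\boxtimes W}$. Let $i$ and $j$ be the inclusions of the parts of the Hecke stack lying over $\Delta$ and over $X^2-\Delta$.

\smallskip\noindent{\bf Step 1.} Local acyclicity gives $i^!\cS\simeq i^*\cS[-2]$, hence an exact sequence
$$
\Ext^1(\cS,\cS)\to\Ext^1(j^*\cS,j^*\cS)\to\End_H(V\otimes W)\xrightarrow{\Gys}\Ext^2(\cS,\cS)\to\Ext^2(j^*\cS,j^*\cS).
$$
The Satake category is semisimple, so the second term equals
$$
\rH^1(X^2-\Delta)\otimes\End_{H\times H}(V\boxtimes W).
$$
The map $\rH^1(X^2)\to\rH^1(X^2-\Delta)$ is onto, because $[\Delta]\ne0$. So the first arrow is onto, and $\Gys$ is injective.

Over $X^2-\Delta$ the two modifications are independent, and our two classes agree. Thus their difference is $\Gys(\Omega_{V,W})$ for a unique $\Omega_{V,W}\in\End_H(V\otimes W)$. By uniqueness, it is natural in $V$ and $W$.

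\smallskip\noindent{\bf Step 2.} Over $X^3$, move $c_V$ first past $\cS_{W_1}$ and then past $\cS_{W_2}$. Restrict the resulting identity to the diagonal $x_2=x_3$, which is transverse to $x_1=x_2$ and to $x_1=x_3$. This gives
$$
\Omega_{V,W_1\otimes W_2}=\Omega_{V,W_1}+\Omega_{V,W_2}.
$$
Multiplicativity of the determinant gives
\begin{equation}\label{eq_mult}
c_{V_1\otimes V_2}=(c_{V_1}\star\id_{V_2}+\id_{V_1}\star\, c_{V_2})|_\Delta.
\end{equation}
Restricting from $X^3$ to $x_1=x_2$, we get in the same way $\Omega_{V_1\otimes V_2,W}=\Omega_{V_1,W}+\Omega_{V_2,W}$. The tensor derivations of the fibre functor of $\Rep(H)$ form $\fh$. So $\Omega_{V,W}$ is the action of a tensor $\Omega\in(\fh\otimes\fh)^H$.

\smallskip\noindent{\bf Step 3.} As $\fh$ is simple, it remains to see that $\Omega\ne0$. Take $V=W=V^\lambda$ with $\lambda\ne0$. Restrict to the section of the Hecke stack over $X^2$ given by $(\cP^0,\cP^0(\lambda x_1+\lambda x_2))$, where $\cP^0$ is the trivial $T$-torsor. There $\cS$ is a shifted local system of rank one, and in both convolutions the intermediate torsor is uniquely determined.

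The two classes become the Chern classes of the relative determinants of $(\cP^0,\cP^0(\lambda x_1))$ and of $(\cP^0(\lambda x_2),\cP^0(\lambda x_1+\lambda x_2))$. Up to an overall sign, a root $\alpha$ contributes $\cO(\alpha(\lambda)^2\Delta)$ to the ratio of these line bundles. So the difference of the two classes is $\pm\kappa(\lambda,\lambda)[\Delta]\ne0$. \qed

\begin{Lm}\label{Lm_xi}
There is a morphism $\xi:\cS_\CC\to\cS_\fh[2]$ over $X$ such that, over the point $x$ and for all $V$, the morphism $c_V$ equals
$$
\cS_V\xrightarrow{\ \xi\star\id\ }\cS_{\fh\otimes V}[2]\longrightarrow\cS_V[2].
$$
The second arrow is given by the action of $\fh$ on $V$.
\end{Lm}

\begin{proof}
Work first over $x$. As $\Rep(H)$ is semisimple, the functor $U\mapsto\Ext^2(\cS_\CC,\cS_U)$ has the form $(E\otimes U)^H$ for some algebraic representation $E$. By duality, $\Ext^2(\cS_V,\cS_V)=(E\otimes\End V)^H$, and $-\star\id_W$ corresponds to $-\otimes\id_W$.

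The class $\Gys(\Omega)$ restricts to zero over the point $(x,x)$. Hence \eqref{eq_mult} and Proposition~\ref{Pp_comm} say that $V\mapsto c_V$ is a tensor derivation with coefficients in $E$. It therefore comes from an element $\xi$ of $(E\otimes\fh)^H=\Ext^2(\cS_\CC,\cS_\fh)$. One recovers $\xi$ from $c_\fh$ by duality and an equivariant projection $\End\fh\to\fh$. This formula defines $\xi$ over all of $X$.
\end{proof}

\subsection{Proof of Proposition~\ref{Pp_extend}}

i) We may assume $V$ irreducible. Put $K=\sT_{V,x}F$. Over a chart on which the gerbe is trivial, $K$ is the direct image of a semisimple perverse sheaf under a projective map. The relative determinant or its inverse is ample for this map. The relative hard Lefschetz theorem holds for all semisimple perverse sheaves \cite{Mo}. So the powers of $c_V$ give isomorphisms $\pH^{-i}(K)\simeq\pH^i(K)$. By Deligne's criterion, $K$ is the sum of its shifted perverse cohomologies. It suffices to prove that $c_V$ induces zero on them.

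By Lemma~\ref{Lm_xi}, $c_V:K\to K[2]$ factors through $\xi(K):K\to\sT_{\fh,x}K[2]$. The latter is the direct sum of shifts of the maps $\xi(P)$, where $P$ runs through the $\pH^i(K)$. Each $P$ is perverse with parameter $\sigma$. Since $\xi$ is defined over $X$, the image of
$$
P\to\pH^2(\sT_{\fh,x}P)
$$
is fixed by $\Gamma$, hence by the element $u$ of Lemma~\ref{Lm_param} ii). But the image of $u$ on the target is $\pH^2(\fs_\sigma\otimes P)=0$.

\smallskip\noindent
ii) Let $\mathcal A$ be the category of nilpotent perverse sheaves all of whose simple subquotients have parameter $\sigma$. By i) and d\'evissage, the functors $\sT_{V,x}$ preserve $\mathcal A$ and are exact on it. Here the d\'evissage is done on open substacks of finite type. This is possible since the restriction of $\sT_{V,x}P$ to one such substack depends only on the restriction of $P$ to another. Thus the framed objects of $\mathcal A$ form an abelian category.

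The object $\tilde F=\sT_{\cO_H,x}F$ of this category is generated by its simple subsheaf $F$. By Zorn's lemma there is a framed subobject that is maximal among those meeting $F$ trivially. The quotient $F_0$ is a simple framed object. Its division algebra of framed endomorphisms embeds into $\Hom(F,F_0)$. This space has countable dimension, because $F$ is simple and $F_0$ is a countable union of constructible subsheaves. So the division algebra is $\CC$.

Hence $R$ acts on $F_0$ through a closed point $\sigma'$ of the scheme $\Spec R/\fm_\sigma R$ of liftings of the parameter. By Section~\ref{Sect_framing}, $F_0$ is a $\sigma'$-Hecke eigen-sheaf.

\smallskip\noindent
iii) Now $\sigma'$ is conjugate to $\sigma$, so after changing the framing by an element of $H$ we get the eigenvalue $\sigma$. It remains to show that $F_0$ is constructible. It is a quotient of $\tilde F/\mathfrak n\tilde F$, where $\mathfrak n\subset R$ is the ideal of $\sigma'$.

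The sheaf $\tilde F$ is the result of acting on $F$ by the equivariant module $\cO_H\otimes R=\cO(H\times Z)$. An element $f\in R$ acts on it as the function $(h,\tau)\mapsto f(h\tau h^{-1})$. The subscheme $h\tau h^{-1}=\sigma'$ of $H\times Z$ is finite over $Z$, because the orbit is closed and the stabilizer is finite. Choose a finite-dimensional subrepresentation $V\subset\cO_H$ that generates its ring of functions as an $R$-module, and generators $f_1,\dots,f_k$ of $\mathfrak n$. They give a surjection of equivariant $R$-modules
$$
(V\otimes R)\oplus(\cO_H\otimes R)^k\to\cO_H\otimes R,
$$
which splits because $H$ is reductive. Acting on $F$, we see that the constructible perverse sheaf $\sT_{V,x}F$ surjects onto $\tilde F/\mathfrak n\tilde F$. \qed

\subsection{Proof of Proposition~\ref{Pp_seed}}

For $\nu\in\Lambda$ consider the projections
$$
\Bun_T^\nu\xleftarrow{\ q\ }\Bun_B^\nu\xrightarrow{\ p\ }\Bun_G .
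$$
The line bundle $p^*\cL$ is the pull-back of the restriction of $\cL$ to $\Bun_T^\nu$. For a twisted local system $K$ on $\Bun_T^\nu$ put $F=p_!q^*K$.

\smallskip\noindent{\bf Step 1.} We show that $F$ is nilpotent. A $B$-structure on $\cP'$ induces one on any modification $\cP$ of it. Stratifying by the degree $\nu-\mu$ of the induced structure, we get a finite filtration of $\sT_VF$ with graded pieces
\begin{equation}\label{eq_gr}
(p\times\id)_!K_\mu,\qquad K_\mu\ \text{a complex on}\ \Bun_B^{\nu-\mu}\times X.
\end{equation}
The complex $K_\mu$ is the direct image with compact support along a locally trivial fibration. Its fibre is the intersection of a semi-infinite orbit with the support of $\cS_V$, and the sheaf being integrated is locally a product. So $K_\mu$ has locally constant cohomology. The gerbe comes from $\Bun_G$, so \eqref{eq_gr} is locally constant along $X$. Now apply Proposition~\ref{Pp_nilp}.

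If $V=V^\mu$, the above fibre is an affine space inside the open stratum. In this case $K_\mu$ is a shift of
\begin{equation}\label{eq_extremal}
m_\mu^*K\otimes\mathcal W_\mu,\qquad m_\mu(\cP,y)=q(\cP)(\mu y),
\end{equation}
where $\mathcal W_\mu$ is a twisted local system of rank one independent of $K$.

\smallskip\noindent{\bf Step 2.} We choose $K$. Take linearly independent $\mu_1,\dots,\mu_r\in N\Lambda$. Take $\nu\in N\Lambda$ so dominant that $\nu$, and all the $\nu-\mu$ occurring in \eqref{eq_gr} for $V=V^{\mu_i}$, are strictly dominant. In strictly dominant degrees the maps $p$ are locally closed embeddings onto distinct Harder--Narasimhan strata \cite{S}.

We have $\Bun_T^\nu\simeq J\times BT$, where $J$ is an abelian variety with $\pi_1(J)=\rH_1(X,\ZZ)\otimes\Lambda$. By Riemann--Roch, $T$ acts on $\cL$ by the character $\kappa(\nu,\cdot)$, which is divisible by $N$. So $\cL$ acquires an $N$-th root after pull-back along the multiplication $[N]:J\to J$. Taking a constituent of a direct image under $[N]$, we obtain an irreducible twisted local system $K^0$ whose pull-back is a sum of objects of rank one. Put $K=K^0\otimes\chi$, where $\chi$ is a character of $\pi_1(J)$ to be chosen.

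Since $p$ is an embedding and $q$ has contractible fibres, $\End(F)=\CC$. So $F$ has a parameter $\sigma$, and so does any simple subquotient of its perverse cohomology.

\smallskip\noindent{\bf Step 3.} We determine the image of $\sigma$. Fix a $T$-torsor $\cP_i$ of degree $\nu-\mu_i$. Only the piece $\mu=\mu_i$ contributes to the restriction of $\sT_{V^{\mu_i}}F$ to $\cP_i\times X$. The corresponding map $X\to J$ induces $\gamma\mapsto\gamma\otimes\mu_i$ on fundamental groups, so it lifts through $[N]$. By \eqref{eq_extremal} and Lemma~\ref{Lm_param} i), $(V^{\mu_i})_\sigma$ has a constituent of rank one of the form
$$
\gamma\mapsto\psi_i(\gamma)\,\chi(\gamma\otimes\mu_i),
$$
with $\psi_i$ independent of $\chi$. Choose $\chi$ so that these $r$ characters are multiplicatively independent.

Then the Zariski closure $L$ of the image of $\sigma$ is a reductive subgroup of $H$ with a surjection onto $\mathbb G_m^r$. As $H$ has rank $r$, the group $L^0$ is a maximal torus, isogenous to this quotient. So $L$ centralizes $L^0$, and $L=L^0$. \qed

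\subsection{Proof of Proposition~\ref{Pp_deform}}

Write $\sigma'=(1+\epsilon a)\sigma$, where $a$ is a $1$-cocycle of $\Gamma$ with values in $\fh_\sigma$.

We work in the DG-categories of framed $D$-modules in sheaves on $\Bun_G\times(X^\circ)^I$. Modifications at distinct points commute. So the Hecke functors over $X^\circ$, and all morphisms between their kernels, act on these categories. By the compatibility with permutations, the isomorphisms $\sT_VF\simeq F\boxtimes_DV_\sigma$ over $X^\circ$ respect the framings. All $\Ext$'s below are taken in these categories.

\smallskip\noindent{\bf Step 1.} Let $V$ be the adjoint representation. By adjunction, $c_V(F):\sT_VF\to\sT_VF[2]$ is a morphism
$$
F\to F\otimes_D\on{R\Gamma}(X^\circ,\End V_\sigma)[2].
$$
A class $z\in\rH_1(X^\circ,(\End V_\sigma)^*)$ is a morphism $\on{R\Gamma}(X^\circ,\End V_\sigma)\to D[-1]$. Composing the two, we get $\theta_z\in\Ext^1(F,F)$.

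Let $W\in\Rep(H)$. Proposition~\ref{Pp_comm}, applied to $F$, gives an identity of endomorphisms of degree $2$ of $F\boxtimes_DV_\sigma\boxtimes_DW_\sigma$:
$$
\sT_W(c_V(F))=c_V(F)\boxtimes\id_{W_\sigma}+\id_F\boxtimes\Gys(\Omega).
$$
Here we used the naturality of $c_V$ to rewrite $c_V(\sT_WF)$, and both compatibilities of Definition~\ref{Def_eigen}. Pair this identity with $z$ in the first variable. The functor $\sT_W$ commutes with this operation, so
\begin{equation}\label{eq_theta}
\sT_W(\theta_z)=\theta_z\boxtimes\id_{W_\sigma}+\id_F\boxtimes\, a_z .
\end{equation}
Up to a sign, $a_z$ is the image of $z$ under
$$
\rH_1(X^\circ,(\End V_\sigma)^*)\to\rH_1(X^\circ,\fh_\sigma)\simeq\rH^1_c(X^\circ,\fh_\sigma)\to\rH^1(X,\fh_\sigma)\subset\rH^1(X^\circ,\fh_\sigma).
$$
The first map is induced by the split surjection $(\End V)^*\to\fh^*$ followed by $\Omega:\fh^*\simeq\fh$. The middle one is Poincar\'e duality. Both arrows are onto, so we can choose $z$ with $a_z=[a]$.

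Let $F'$ be the framed extension of $F$ by $F$ with class $\theta_z$. It is perverse and nilpotent. We make it a $D'$-module as in the statement.

\smallskip\noindent{\bf Step 2.} We compute the action of $R$ on $F'$. Let $M$ be the $D$-module of framed $D$-linear endomorphisms of $F$. Let $m\in M$ act on $F'$ as $F'\to F\xrightarrow{m}F\to F'$. Then the commutative algebra $D\oplus M$, in which $M^2=0$, acts on $F'$ by framed endomorphisms, and $\id_F\in M$ acts as $\epsilon$.

The ring $R$ acts through $\sigma$ on the subobject $F$ and on the quotient $F$. So it acts on $F'$ through a point
$$
\sigma''=(1+b)\sigma\in Z(D\oplus M),
$$
where $b$ is a cocycle with values in $\fh_\sigma\otimes_DM$. By Section~\ref{Sect_framing}, $\sT_WF'$ is obtained from $F'\boxtimes_DW_\sigma$ by multiplying the monodromy by $1+b$. Hence the class $\sT_W(\theta_z)$ of this extension is the sum of $\theta_z\boxtimes\id$ and the image of $[b]$ under
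$$
\rH^1(X^\circ,\End W_\sigma\otimes_DM)\to\Ext^1(F\boxtimes_DW_\sigma,F\boxtimes_DW_\sigma).
$$
This map is injective, because $F$ has no negative self-extensions.

Take for $W$ the adjoint representation, so that $\fh$ is a direct summand of $\End W$. Restriction from $X$ to $X^\circ$ is injective on $\rH^1$. So comparison with \eqref{eq_theta} shows that $b-a\otimes\id_F$ is the coboundary of an element of $\fh\otimes M$. Thus $\sigma''$ is conjugate to the image of $\sigma'$ by an element of $H(D\oplus M)$. Change the framing of $F'$ by this element. The new framing is $D'$-linear, and $R$ now acts through $\sigma'$. We conclude by Section~\ref{Sect_framing}. \qed

\subsection{Proof of Proposition~\ref{Pp_spread}}

The component is irreducible by Section~\ref{Sect_Z}. So there are a smooth connected affine curve $\Spec A$, a point $\tau\in Z(A)$, and closed points $s_0,s_1\in\Spec A$ at which $\tau$ specializes to $\sigma_0$ and $\sigma$ respectively. Let $e$ be the fraction field of $A$, and let $t\in A$ be a local parameter at $s_0$.

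\smallskip\noindent{\bf Step 1.} Put
$$
D_n=\CC[\epsilon_1,\dots,\epsilon_n]/(\epsilon_1^2,\dots,\epsilon_n^2).
$$
Map $A\subset\CC[[t]]$ to $D_n$ by $t\mapsto\epsilon_1+\dots+\epsilon_n$, and let $\tau_n\in Z(D_n)$ be the image of $\tau$. Let $F_0$ be the given eigen-sheaf. Repeated use of Proposition~\ref{Pp_deform} gives nilpotent perverse $\tau_n$-Hecke eigen-sheaves $F_n$, each an iterated extension of copies of $F_0$. The element $t^n=n!\,\epsilon_1\cdots\epsilon_n$ acts on $F_n$ as $n!$ times a composite
$$
F_n\twoheadrightarrow F_0\hookrightarrow F_n .
$$

Choose a chart on which $F_0\ne0$, with a stratification adapted to $\Nilp$. Let $y$ be a point of a stratum that is open in the support of $F_0$. Near $y$ all the $F_n$ are local systems on this stratum, with the same shift. So the costalks $i_y^!F_n$ lie in a single degree $k$, independent of $n$, and $t^n$ is nonzero on $\rH^k(i_y^!F_n)$.

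\smallskip\noindent{\bf Step 2.} View each $F_n$ as a $\tau$-Hecke eigen-sheaf with coefficients in $A$. Form the product
$$
Q=\prod_{n\ge0}F_n
$$
\emph{in the category of twisted ind-constructible sheaves over $A$}.

The functors $\sT_V$ commute with products, for all $V\in\Rep(H^I)$. Indeed, $\cS_V$ is universally locally acyclic with respect to $h$. Hence $\cS_V\otimes h^*F\simeq\mathcal Hom(\cS_V^\vee,h^!F)$, where $\cS_V^\vee$ is the relative Verdier dual, and $\sT_V$ is a composite of right adjoints. The same holds for the external product with a local system of finite projective $A$-modules on $X^I$. So the isomorphisms of Definition~\ref{Def_eigen} and their compatibilities pass to the product, and $Q$ is a $\tau$-Hecke eigen-sheaf.

Restriction to a smooth chart and the functor $i_y^!$ are right adjoints as well. Therefore
$$
\rH^k(i_y^!Q)=\prod_n\rH^k(i_y^!F_n).
$$
By Step~1 this $\CC[[t]]$-module is not torsion, so it is not torsion over $A$. The functor $i_y^!$ is continuous and has finite cohomological amplitude. Hence $\pH^j(Q)\otimes_Ae\ne0$ for some $j$.

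\smallskip\noindent{\bf Step 3.} The quotient of $\pH^j(Q)$ by its torsion is nonzero, and it is the union of its subobjects that are constructible over $A$. Let $P$ be a nonzero such subobject. Then
$$
P\subset P\otimes_Ae\subset\pH^j(Q\otimes_Ae).
$$
The object $Q\otimes_Ae$ is a Hecke eigen-sheaf over a field, so it is nilpotent by Proposition~\ref{Pp_nilp}. Each $f\in R^H$ acts on it by $f(\tau)\in A$. Singular support can only decrease on passing to perverse subquotients, and the action of $R^H$ is natural. So $P$ is nilpotent, and $f$ acts on $P$ by $f(\tau)$.

Let $\bar P$ be the quotient of $P$ by the maximal ideal of $s_1$. It is a nilpotent perverse sheaf, constructible over $\CC$, with parameter $\sigma$. On an open part of its support, $P$ is a shifted local system of nonzero finitely generated torsion-free $A$-modules. So $\bar P\ne0$ by Nakayama's lemma. Any simple subquotient of $\bar P$ has the required properties. \qed

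\appendix

\section{Singular support}
\label{App}

\subsection{} We prove Proposition~\ref{Pp_nilp}, following the method of (\cite{AGKRRV}, Section~20). Let $P$ be a constructible subquotient of some $\pH^j(F)$. Suppose that $\SiSu(P)$ contains a Higgs bundle $(\cP',\varphi)$ which is not nilpotent.

\subsubsection{} Choose $y\in X$ at which $\varphi$ is not nilpotent, and a local coordinate $s$ at $y$. Trivialize $\cP'$ on the formal disc so that $\varphi=a(s)\,ds$ and the semisimple part $a_0\ne0$ of $a(0)$ lies in $\on{Lie}T$. Let $\fl$ be the centralizer of $a_0$. The operator $\on{ad}a(0)$ is invertible on $\fg/\fl$, so by successive approximation we may assume $a\in\fl[[s]]$.

Choose $\lambda\in N\Lambda$ central in $\fl$ with $\kappa(\lambda,a_0)\ne0$. Let $\cP$ be the modification at $y$ for which $\cP'=\cP(\lambda y)$. As $s^\lambda$ commutes with $a$, the field $\varphi$ is regular on $\cP$ too. Put $V=V^\lambda$.

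Let $U$ be a chart at $\cP$ on which the gerbe is trivial. Let $\pi:Y\to U\times X$ be the support of $\cS_V$ in the Hecke stack over $U\times X$, and let $Y^\circ\subset Y$ be the open stratum. Our modification is a point $z\in Y^\circ$ over a point $w\in U\times X$. On $Y^\circ$ the map $h$ is smooth, and $\cS_V$ is a shifted local system of rank one. We need two facts.

\smallskip\noindent
a) \emph{At $z$ one has $h^*\varphi=\pi^*(\varphi,\eta)$ with $0\ne\eta\in T_y^*X$.} A tangent vector that fixes $y$ is represented by a \v Cech cocycle with values in $\fg_\cP\cap\fg_{\cP'}$, and the two pull-backs of $\varphi$ agree on it. Moving $y$ with $\cP'$ fixed deforms $\cP$ by the cocycle $\pm\lambda/s$. Its pairing with $\varphi$ is $\pm\kappa(\lambda,a_0)\ne0$.

\smallskip\noindent
b) \emph{The point $z$ is isolated among the $z'\in Y^\circ\cap\pi^{-1}(w)$ at which $\pi^*(\varphi,\eta)$ vanishes along the fibre of $h$.} Indeed, by the residue pairing this condition forces $\varphi$ to be regular on $h(z')$. So $z'$ is a zero of the vector field defined by $a$ on the $G[[s]]$-orbit $Y^\circ\cap\pi^{-1}(w)$. The tangent space at $z$ is a subquotient of $(\fg/\fl)[[s]]$, on which $\on{ad}a$ is invertible. Thus the zero $z$ is nondegenerate.

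\subsubsection{} Let $f$ be a function near $w$ with $f(w)=0$ and $df_w=(\varphi,\eta)$. Write $\phi_f$ for the t-exact functor of vanishing cycles, extended to ind-objects by continuity. As $\eta\ne0$, the hypothesis on $F$ shows that
\begin{equation}\label{eq_van}
\phi_f(\sT_VF)\simeq\pi_*\phi_{f\pi}(\cS_V\otimes h^*F)
\end{equation}
has no perverse cohomology near $w$.

Let $C\subset Y$ be the closed set obtained by removing the points of $Y^\circ$ at which $(h,f\pi)$ is smooth. The vanishing cycles on the right of \eqref{eq_van} are supported on $C$. By b), $z$ is isolated in its fibre of $C$. After an \'etale base change at $w$, therefore, $C$ has an open and closed part $C_1\subset Y^\circ$ which contains $z$ and is finite over $U\times X$.

The contribution of $C_1$ is a direct summand of \eqref{eq_van}. Direct image under a finite map is t-exact and faithful on perverse sheaves. So $\phi_{f\pi}(h^*F)$ has no perverse cohomology near $z$. By exactness, $\phi_{f\pi}(h^*P)=0$ near $z$, for every $f$ as above.

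On the other hand, $d(f\pi)_z\in\SiSu(h^*P)$ by a). The image of $\SiSu(\cS_V\otimes h^*P)$ in $T^*(U\times X)$ under the correspondence given by $\pi$ is isotropic. If the second order part of $f$ is general, the graph of $df$ meets this image in an isolated point over $w$. Since $C_1$ is finite over the base, $z$ is then an isolated characteristic point of $f\pi$ for $h^*P$. By the Milnor formula (\cite{KS}, Chapter~IX), the total dimension of $\phi_{f\pi}(h^*P)_z$ is the local intersection number of the graph of $d(f\pi)$ with the characteristic cycle. This cycle is effective because $P$ is perverse, so the number is positive. This is a contradiction. \qed

\end{document}
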